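\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\scal}[1]{\langle #1\rangle}

\title{The Lifshitz law for the dynamical $\Phi^4_3$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
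\maketitle

\begin{abstract}
We show that at low temperature a droplet of size $L$ in the dynamical $\Phi^4_3$ model has a lifetime of order $L^2$, up to logarithmic factors. This is the scaling predicted by Lifshitz, and we obtain it at fixed positive temperature, with no small noise or mean field limit. The main tool is a comparison principle: an equilibrium state which is dragged at speed $v$ stays below the solution, provided that a field of order $v$ (up to a logarithm) is left to spare. It is proved on the lattice approximations of the model, but it expresses the continuous translation symmetry which only appears in their limit.
\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the competition between the two phases of the dynamical $\Phi^4_3$ model
\begin{equation}\label{e:Phi}
\partial_t\Phi=\Delta\Phi+(\infty-a)\Phi-\lambda\Phi^3+g+\sqrt2\,\xi \tag{$\Phi^4_3$}
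\end{equation}
on a large torus $\T=(\R/N\Z)^3$. Here $\xi$ is space-time white noise, $g$ is a bounded external field, and $\infty$ stands for the usual renormalisation. Solutions were constructed in \cite{Hai14} and are global by \cite{MW17}. Hairer and Matetski \cite{HM18} showed that they are limits of lattice dynamics, and used this to prove that the $\Phi^4_3$ measure $\mu$ is invariant when $g=0$. For general $g$ the invariant measure is $\mu_g\propto e^{\Phi(g)}\mu$.

One motivation given in \cite{HM18} is the link with Glauber dynamics for Ising-type models, which has since been confirmed in \cite{GMW25}. From this point of view the interesting questions concern large $N$. At high temperature, relaxation is exponentially fast uniformly in the volume \cite{BD24,DHYZ25}. At low temperature there are two phases, and Chandra, Gunaratnam and Weber \cite{CGW22} showed that the relaxation time is at least $e^{cN^2}$. We use their parametrisation of this regime,
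\begin{equation}\label{e:param}
\lambda=4/\beta\;,\qquad a=-4\;,\qquad \m=\sqrt\beta\;,
\end{equation}
with the finite part of the renormalisation fixed as in their article. The potential is then $(\Phi^2-\beta)^2/\beta$, with wells at $\pm\m$.

Between these two time scales lies the motion of interfaces. Lifshitz \cite{Lif62} predicted that an interface moves at a speed proportional to its curvature, so that a droplet of size $L$ disappears after a time of order $L^2$; see also \cite{Spo93}. For the Ising model this is known at zero temperature \cite{CMST11,Lac13,LST14}, and motion by mean curvature has been derived in the limit of infinite interaction range \cite{DOPT94,KS95}. At positive temperature, lower bounds of nearly the predicted order were obtained in \cite{BM02}. The difficulty is the upper bound. For the relaxation time of a box with plus boundary conditions, the best bounds known to us are $L^{O(\log L)}$ in two dimensions \cite{LMST13} and roughly $e^{L}$ in three \cite{Sug02}. We are not aware of a proof of the Lifshitz law at fixed positive temperature for any short range model, nor of any polynomial bound on the lifetime of a droplet for \eqref{e:Phi}.

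To state our result, let $N$ be a power of $2$ and let $n$ be the smallest power of $2$ with $n\ge 8\log N$. We partition $\T$ into cubes of side $n$, called \emph{blocks}, and write $\Phi_{t,B}$ for the average of $\Phi_t$ over a block $B$. Let $Q=[0,L)^3$, where $L\le N/4$ is a multiple of $n$. We prepare a droplet in $Q$ by bringing the system to equilibrium in the field
\[
k=H\1_{Q^c}-H\1_Q\;,
\]
with $H>0$ fixed. At time $0$ this field is replaced by $g$. The two cases of interest are $g=H\1_{Q^c}$, which plays the role of plus boundary conditions for $Q$, and $g=0$.

\begin{theorem}\label{t:main}
There is $\beta_0$ such that for all $\beta\ge\beta_0$ and $H>0$ there is a constant $C$ with the following property. Let $N\ge C$, let $0\le g\le H\1_{Q^c}$, and let $\Phi$ solve \eqref{e:Phi} with the parameters \eqref{e:param} and with an initial condition of law $\mu_k$, independent of $\xi$.
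\begin{enumerate}
\item[(i)] For $t\ge1$,
\[
\frac{n^3}{L^3}\sum_{B\subset Q}\P\Big(\Phi_{t,B}>-\frac\m2\Big)\le C(\log N)^{1/2}\Big(\frac t{L^2}\Big)^{1/4}.
\]
\item[(ii)] If $g=H\1_{Q^c}$ and $1\le t\le N^2$, then
\[
\frac{n^3}{L^3}\sum_{B\subset Q}\P\Big(\Phi_{t,B}<\frac\m2\Big)\le C(\log N)^{7/4}\Big(\frac{L^2}t\Big)^{1/2}.
\]
\item[(iii)] For $1\le t\le e^N$ and every block $B\subset\T$,
\[
\P\Big(\Phi_{t,B}<\frac\m2\Big)\le C(\log N)^{3/2}\Big(\frac{L^2}{N^2}+\frac{N^2\sqrt{\log N}}t\Big)^{3/2}.
\]
\end{enumerate}
\end{theorem}

Inserting the relevant values of $t$ gives the Lifshitz law in its usual form.

\begin{corollary}\label{c:main}
Let $\beta\ge\beta_0$ and $L\to\infty$. Assume either that $g=H\1_{Q^c}$ and $L(\log L)^2\le N\le L^{p}$ for a fixed $p$, or that $g=0$ and $N$ is of order $L\log L$. Then the proportion of blocks of $Q$ with $\Phi_{t,B}\le-\m/2$ tends to $1$ in probability at time $t=L^2(\log L)^{-3}$, while the proportion with $\Phi_{t,B}\ge\m/2$ tends to $1$ at time $t=L^2(\log L)^4$.
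\end{corollary}

\begin{remark}
By monotonicity, (i) holds for every initial law below $\mu_k$, and (ii), (iii) hold for every initial law above it. We do not treat worst case initial data, and we do not identify the limiting motion of the interface. For $g=0$ the conclusion is local: (iii) shows that the minus phase is unlikely to be seen at any given place, but it does not show that its total volume is $o(L^3)$.
\end{remark}

The upper bounds rest on a second result, which does not involve the phase structure. It requires only the standard bound \eqref{e:M} below on the magnetisation.

\begin{theorem}\label{t:barrier}
Let $\lambda>0$ and $a\in\R$ satisfy \eqref{e:M}, and let $H>0$. There is $C$ such that the following holds for $N\ge C$, with $K=C\sqrt{\log N}$. Let $g,h$ be bounded by $H$, with $h$ also $H$-Lipschitz. Let $e$ be a coordinate vector, let $v,T>0$ with $vT\le N$, and set $h_s=h(\cdot-vse)$. If
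\[
h_s+Kv\le g\qquad\text{for all }s\in[0,T]\;,
\]
then the solution of \eqref{e:Phi} with initial law $\mu_h$ satisfies $\E F(\Phi_T)\ge\mu_{h_T}(F)-N^{-10}$ for every smooth increasing cylinder function $F$ with values in $[0,1]$.
\end{theorem}

Let us explain how the two theorems are related. Because of surface tension, the plus phase survives in a tube of width $L$ even in a negative field of order $1/L$. By Theorem~\ref{t:barrier}, this spare field allows us to push such a tube through $Q$ at speed roughly $1/L$, which takes a time roughly $L^2$. Comparison with moving barriers is classical for the deterministic Allen--Cahn equation, and censoring \cite{PW13} plays a similar role for Glauber dynamics. Here the barriers are the Gibbs measures themselves, so that we need no information on the microscopic structure of the interface.

Formally, Theorem~\ref{t:barrier} says that the drift $v\,\partial_e\Phi$ which generates translations can be dominated by a constant field. This is false as it stands, since $\partial_e\Phi$ has regularity below $-\frac32$. We show that it becomes true after averaging, when tested against increasing observables. To this end we observe the field through white noise, which is one step of the stochastic localisation of \cite{Eld13}. As in the work of Bauerschmidt and Dagallier \cite{BD24}, the resulting conditional measures are controlled by combining the inequality of Ding, Song and Sun \cite{DSS23} with the bounds of \cite{BFS83}. We deduce from these inputs that conditional covariances gain almost one derivative in $L^1$, and that conditional means have some H\"older regularity. Together these absorb the derivative $\partial_e$.

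The estimate is obtained for the discretisations of \cite{HM18}, with an error which vanishes with the mesh size. It therefore says nothing about a lattice model with fixed mesh in a large volume.

\subsection*{Structure of the article}

Section~\ref{s:lattice} introduces the lattice approximations and collects the known results that we use. In Section~\ref{s:aux} we define the auxiliary field and prove the two regularity estimates. Section~\ref{s:barriers} contains the proof of Theorem~\ref{t:barrier}, in a slightly more general form. Section~\ref{s:statics} provides equilibrium estimates; low temperature enters only through them. Theorem~\ref{t:main} is proved in Section~\ref{s:proof}.

\subsection*{Notations and conventions}

We write $x\lesssim y$ if $x\le Cy$. Unless they are called absolute, constants may depend on $\lambda$, $H$ and a bound on $|a|$, but not on $N$, $L$, time or the mesh size $\eps$. We always assume that $N$ is large, and that $\eps$ is small depending on $N$.

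On the grid $\Lambda=\eps\Z^3/N\Z^3$, with $\eps$ dyadic, we write $\int$ for $\eps^3\sum$. The pairing $\scal{\cdot,\cdot}$, the norms $\|\cdot\|_p$, convolutions, white noise and the gradient $\nabla$ of a function on $\R^\Lambda$ all refer to this measure. Functions on $\T$ are discretised by taking cell averages. The symbol $\preceq$ denotes stochastic domination, $\Ent(\cdot\,|\,\cdot)$ is the relative entropy, and $|x|$ is the distance from $x$ to the origin of the torus.

\section{Lattice approximations}\label{s:lattice}

In this section we recall the lattice model and derive from the known correlation inequalities a resolvent bound, which will be used repeatedly.

\subsection{Definitions and known results}

With $\Delta$ now denoting the nearest neighbour Laplacian and $C_\eps$ the kernel of $(1-\Delta)^{-1}$, set
\[
S_\rho(\ph)=\int\Big(\frac12\ph(-\Delta\ph)+\frac\lambda4\ph^4+\frac{\rho+c_\eps}2\ph^2\Big)\;,\qquad c_\eps=-3\lambda C_\eps(0)+6\lambda^2\!\int C_\eps^3\;.
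\]
Other conventions for the counterterm amount to a bounded change of the mass, which is harmless for us. Let $\mu^\rho_h\propto e^{-S_\rho(\ph)+\scal{h,\ph}}d\ph$ and, until the limit $\eps\to0$ is taken, write $\mu_h=\mu_h^a$. We set $G_\rho(x)=\mu^\rho_0(\ph_0\ph_x)$ and $\chi_\rho=\int G_\rho$. The semigroup of
\[
d\ph=\big(-\nabla S_a(\ph)+g\big)\,dt+\sqrt2\,dW
\]
is denoted by $P_t$ and its generator by $\mathcal L$. This dynamic is monotone in the initial condition and in $g$.

\medskip\noindent\textit{Convergence.}
For fixed $N$ and bounded $h$, the lattice measure $\mu_h$ converges to its continuum counterpart as $\eps\to0$, together with the exponential moments of linear observables. The law at time $t$ of the lattice dynamic started from $\mu_h$ converges to that of \eqref{e:Phi}. Both convergences hold in $\mathcal C^\alpha$ for $\alpha<-\frac12$, on which block averages are continuous. This is \cite[Thm.~1.1]{HM18}, combined with global existence \cite{MW17} and, for arbitrary coupling, with \cite{GH21} and \cite[Thm.~2.2]{HS22}. The field $g$ is a Cameron--Martin shift of the noise and does not affect convergence in probability.

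\medskip\noindent\textit{Correlation inequalities.}
By a \emph{$\ph^4$ measure} we mean a measure of the form $\mu^\rho_h$ on a subset of $\Lambda$, with the remaining spins set to zero, where $\rho$ and $h$ may depend on the site. Its density is log-supermodular, so it is associated (FKG), and so are its conditional laws. In a non-negative field, correlations increase with the field and the couplings and decrease with $\rho$ and $\lambda$ (Griffiths), while the covariances $\Cov(\ph_x,\ph_y)$ decrease with the field (GHS); see \cite{SG73,GJ87}.

Finally, let $m_x(h)$ be the mean of $\ph_x$ in the field $h$. By \cite[Thm.~1.1]{DSS23}, transferred from Ising spins as in \cite{SG73,BD24},
\begin{equation}\label{e:DSS}
m_x(h'+h)-m_x(h'-h)\le 2m_x(h)\qquad\text{for all }h'\text{ and all }h\ge0\;.
\end{equation}
In particular, covariances are largest in zero field. Every $\ph^4$ measure whose mass is at least $\rho$ therefore satisfies
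\begin{equation}\label{e:cov}
0\le\Cov(\ph_x,\ph_y)\le G_\rho(x-y)\;.
\end{equation}

\noindent\textit{Large mass.}
There is $r_0$ such that
\begin{equation}\label{e:BFS}
\|G_\rho-(\rho-\Delta)^{-1}\|_1\lesssim\rho^{-3/2}\;,\qquad\|G_\rho\|_{5/2}\lesssim1\qquad(r_0\le\rho\le\eps^{-2})\;.
\end{equation}
Indeed, \cite[Thm.~6.1]{BFS83} states that at unit mass and small coupling the two-point function differs from the free one by $O(\lambda^2)$ in $L^1\cap L^\infty$; see \cite[Sec.~4]{BD24} for the argument on tori. One obtains \eqref{e:BFS} by rescaling, since matching the counterterms to the mass changes $\rho$ by $O(\sqrt\rho)$.

For $\rho\ge\eps^{-2}$ we have $c_\eps\ge-C\sqrt\rho$, and $G_\rho\le(\rho+c_\eps-\Delta)^{-1}$ by Griffiths' inequality. Hence
\begin{equation}\label{e:chi}
\chi_\rho\le\rho^{-1}+C\rho^{-3/2}\qquad\text{for all }\rho\ge r_0\;.
\end{equation}
We fix a sufficiently large constant $r\ge r_0$ such that $\sigma=r-a\ge1$. For the probability kernel $R_s=s(s-\Delta)^{-1}$, \eqref{e:BFS} gives
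\begin{equation}\label{e:Rs}
\|sG_{r+s}-R_s\|_1\lesssim s^{-1/2}\qquad(1\le s\le\eps^{-2}/4)\;.
\end{equation}

\noindent\textit{Magnetisation.}
We assume that for every constant field $H$,
\begin{equation}\label{e:M}
\sup_N\lim_{\eps\to0}\mu_H(\ph_0)<\infty\;.
\end{equation}
This is a standard consequence of ultraviolet stability, see \cite{BG20}. In the regime of Theorem~\ref{t:main} it follows directly from \eqref{e:CGW} below.

\subsection{A resolvent inequality}

\begin{lemma}\label{l:res}
Let $\ph$ be sampled from a $\ph^4$ measure with mass $\rho(\cdot)$, let $s(\cdot)\ge0$ be such that $\rho+s\ge\rho'$ for a constant $\rho'$, and let $Y=s\ph+\sqrt s\,w$ for an independent white noise $w$. For an increasing function $u$, set $c(x)=\Cov(\ph_x,u)$ and $c'(x)=\Cov(\ph_x,u\,|\,Y)$. Then
\[
0\le c\le\E c'+G_{\rho'}*(sc)\;.
\]
\end{lemma}

\begin{proof}
Given $Y$, the law of $\ph$ is the $\ph^4$ measure with mass $\rho+s$ and with $Y$ added to the field. Let $m_x(Y)$ and $U(Y)$ be the conditional means of $\ph_x$ and $u$, so that $c(x)=\E c'(x)+\Cov(m_x,U)$. The function $U$ is increasing, and so is $(G_{\rho'}*Y)(x)-m_x(Y)$ by \eqref{e:cov}. Since $Y$ is associated,
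\[
\Cov(m_x,U)\le\Cov\big((G_{\rho'}*Y)(x),U\big)=\Cov\big((G_{\rho'}*Y)(x),u\big)=\big(G_{\rho'}*(sc)\big)(x)\;.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:grad}
For $\rho\ge r$, every field $h$ and every smooth increasing $u$,
\begin{equation}\label{e:grad}
\rho\,\|\Cov^\rho_h(\ph,u)\|_1\lesssim\mu_h^\rho\big(\|\nabla u\|_1\big)\;.
\end{equation}
Moreover, $\int|x|^2G_r(x)\,dx\lesssim1$.
\end{lemma}

\begin{proof}
Let $A_\rho$ be the best constant in \eqref{e:grad}. Integration by parts and FKG give
\[
\mu^\rho_h(\|\nabla u\|_1)=\Cov\Big(\int\lambda\ph^3+(\rho+c_\eps)\ph\,,\,u\Big)\ge(\rho+c_\eps)\|c\|_1\;,
\]
so $A_\rho\le2$ for $\rho\ge\eps^{-2}$. Lemma~\ref{l:res} with $s=\rho$ gives $(1-\rho\chi_{2\rho})\|c\|_1\le\E\|c'\|_1$. By \eqref{e:chi} this implies $A_\rho\le(1+C\rho^{-1/2})A_{2\rho}$, and \eqref{e:grad} follows by iteration.

In zero field and with $u=\ph_0$, the same lemma gives $G_\rho\le G_{2\rho}+\rho\,G_{2\rho}*G_\rho$. Set $I_\rho=\int|x|^2G_\rho$. On the torus one has $|x+y|^2+|x-y|^2\le2|x|^2+2|y|^2$, so that
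\[
(1-\rho\chi_{2\rho})I_\rho\le(1+\rho\chi_\rho)I_{2\rho}\;.
\]
Hence $\rho^2I_\rho\le(1+C\rho^{-1/2})(2\rho)^2I_{2\rho}$. For $\rho\ge\eps^{-2}$ we have $\rho^2I_\rho\lesssim1$ by comparison with the free kernel, and we conclude by iteration again.
\end{proof}

\section{The auxiliary field}\label{s:aux}

In this section we couple $\ph$ to a noisy observation $\eta$, and we estimate the spatial regularity of means and covariances conditioned on $\eta$.

\subsection{Definition and basic properties}

Let $\P_0$ be the law of $(\ph,\eta)$, where $\ph\sim\mu_0$ and $\eta=\sigma\ph+\sqrt\sigma\,w$. Its density is proportional to $\exp(-S_r(\ph)+\scal{\eta,\ph}-\|\eta\|_2^2/2\sigma)$. For a smooth function $\W$ with bounded gradient, we define
\[
\P^\W\propto e^{\W(\eta)}\,\P_0\;,\qquad h^\W(\eta)=\sigma\nabla\W(\eta)\;,
\]
and we denote by $\nu^\W$ the law of $\ph$ under $\P^\W$. If $\W=\scal{h,\eta}/\sigma$ we write $\P_h$ instead. In that case $\ph\sim\mu_h$, $\eta=h+\sigma\ph+\sqrt\sigma\,w$, and the joint density is log-supermodular. The following facts are immediate.
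\begin{itemize}
\item Under any $\P^\W$, the law of $\ph$ given $\eta$ is $\mu^r_\eta$. We write $m(\eta)$ for its mean.
\item The logarithmic gradient of $d\nu^\W/d\mu_0$ is $\E^\W[h^\W|\ph]$.
\item If $h^\W(\eta)\le h$ for all $\eta$, then $\P^\W\preceq\P_h$, because the density of one with respect to the other is monotone. The same holds conditionally on any set of coordinates, and with the inequalities reversed.
\end{itemize}
We call $\W$ \emph{admissible} if, for every $\eta$, the function $x\mapsto h^\W(\eta)(x)$ is bounded by $H$ and $H$-Lipschitz.

The second part of the next lemma is a variant of an observation of Newman \cite{New80}.

\begin{lemma}\label{l:mom}
Let $f\ge0$ be a function on $\Lambda$.
\begin{enumerate}
\item[(a)] If the law of $\eta$ lies stochastically between its laws under $\P_{-H}$ and $\P_H$, then $\log\E e^{\pm\scal{f,\eta}}\lesssim\|f\|_1+\|f\|_2^2$. In particular $\|\scal{f,\eta}\|_{L^q}\lesssim\|f\|_1+\sqrt q\|f\|_2$ for $q\ge2$.
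\item[(b)] If $\eta$ is associated and $0\le\nabla Z\le f$, then $\E\psi(Z-\E Z)\le\E\psi(\scal{f,\eta}-\E\scal{f,\eta})$ for every convex $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), monotonicity and symmetry reduce the claim to a bound on $\mu_H(e^{\sigma\scal{f,\ph}})$. Set $M=\mu_H(\ph_0)$. By GHS, the covariance of $\ph$ in any field above $H$ has operator norm at most $\partial_HM\le M/H$. Hence
\[
\log\mu_H(e^{\scal{f,\ph}})\le M\|f\|_1+\frac M{2H}\|f\|_2^2\;,
\]
and we use \eqref{e:M}. For (b), set $Z'=\scal{f,\eta}-Z$. By convexity, the difference of the two sides is at least $\Cov(\psi'(Z-\E Z),Z')$, which is a covariance of increasing functions.
\end{proof}

From now on $e$ is one of the six unit coordinate vectors and $D_\ell f=f(\cdot-\ell e)-f$.

\subsection{Regularity of covariances}

The following bound uses the fact that a one-sided inequality between two functions of nearly equal integral controls their distance in $L^1$.

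\begin{lemma}\label{l:c}
Let $u\colon\R^\Lambda\to[0,1]$ be smooth and increasing. Set $c_\eta=\Cov^r_\eta(\ph,u)$ and $\mathfrak d(\eta)=\min\{\mu^r_\eta(\|\nabla u\|_1),N^{3/2}\}$. Then, for all $\eta$ and all dyadic $\ell\in[2\eps,1]$,
\[
\|c_\eta\|_2\lesssim1\;,\qquad\|c_\eta\|_1\lesssim\mathfrak d(\eta)\;,\qquad\|D_\ell c_\eta\|_1\lesssim\ell\log(2/\ell)\,\mathfrak d(\eta)\;.
\]
\end{lemma}

\begin{proof}
By \eqref{e:cov} and Cauchy--Schwarz, $\|\Cov^\rho_h(\ph,u)\|_2\le\chi_\rho^{1/2}$ for any $\rho$ and $h$. Together with \eqref{e:grad}, this gives the first two bounds. It also gives $\E\|c'\|_1\lesssim s^{-1/2}\mathfrak d$, where $c'$ is as in Lemma~\ref{l:res} with a constant $s\in[1,\eps^{-2}/4]$.

By that lemma the function $\E c'+sG_{r+s}*c-c$ is non-negative. Its $L^1$ norm is therefore
\[
\E\|c'\|_1+(s\chi_{r+s}-1)\|c\|_1\lesssim s^{-1/2}\mathfrak d\;.
\]
Using \eqref{e:Rs}, we obtain $\|(1-R_s)c\|_1\lesssim s^{-1/2}\mathfrak d$. Now let $\ell=2^{-J}$. Since $R_{4s}-R_s=\frac34R_{4s}(1-R_s)$,
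\[
c=R_1c+\frac34\sum_{0\le j<J}R_{4^{j+1}}(1-R_{4^j})c+(1-R_{4^J})c\;.
\]
The free kernel satisfies $\|D_\ell R_s\|_1\lesssim\ell\sqrt s$, so each of these $J+2$ terms contributes $O(\ell\,\mathfrak d)$ to $\|D_\ell c\|_1$.
\end{proof}

\subsection{Regularity of the conditional mean}

We estimate increments of $m$ by reflection, in the spirit of \cite{Bra69}. Consider a reflection $\mathsf R$ of $\Lambda$ in a plane of sites orthogonal to $e$. Its fixed set $P$ consists of two planes, which cut $\Lambda$ into two halves $\Lambda_\pm$. Let $G^+$ be the two-point function of the $\ph^4$ measure on $\Lambda_+$ with mass $r$ and zero field, and let $d(x)$ be the distance from $x$ to $P$.

\begin{lemma}\label{l:Dir}
There is $\kappa\in(0,1)$ such that $\|G^+(x,\cdot)\|_1+\|G^+(x,\cdot)\|_2\lesssim d(x)^\kappa$ for $x\in\Lambda_+$.
\end{lemma}

\begin{proof}
Since $G^+\le G_r$ and $\|G_r\|_{5/2}\lesssim1$, it suffices by interpolation to bound $y(x)=\|G^+(x,\cdot)\|_1$. We extend $y$ by zero outside $\Lambda_+$ and note that $y\le\chi_r$. Lemma~\ref{l:res} with $u=\int\ph$, together with \eqref{e:Rs}, gives $y\le R_sy+Cs^{-1/2}$.

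Let $d=d(x)\le\frac12$ and $s=(2d)^{-2}$. A random step with law $R_s$ has a component along $e$ which is two-sided geometric with variance $8d^2$. With probability at least an absolute constant $c>0$ it takes $x$ out of $\Lambda_+$. Setting $A=\max y(x)/d(x)^{\kappa_0}$, H\"older's inequality gives
\[
y(x)\le A\,(4d)^{\kappa_0}(1-c)^{1-\kappa_0}+Cd\;.
\]
For $\kappa_0$ small we have $4^{\kappa_0}(1-c)^{1-\kappa_0}<1$, so $A\lesssim1$.
\end{proof}

\begin{lemma}\label{l:m}
Let $\W$ be admissible. Under $\P^\W$, for all $x$, all $q\ge2$ and all dyadic $\ell\in[2\eps,1]$,
\[
\|m_x(\eta)\|_{L^2}\lesssim1\;,\qquad\|(D_\ell m(\eta))_x\|_{L^q}\lesssim\sqrt q\,\ell^\kappa\;.
\]
\end{lemma}

\begin{proof}
Since $m_x$ is increasing, it suffices to prove the first bound under $\P_{\pm H}$. There its mean is $\pm\mu_H(\ph_0)$, and its variance is bounded by Lemma~\ref{l:mom} because $0\le\nabla m_x\le G_r(x-\cdot)$.

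For the second bound, let $\mathsf R$ exchange $x$ and $x-\ell e$, with $x\in\Lambda_+$. Set $\zeta=\ph|_P$, $f=G^+(x,\cdot)$ and $Z(\zeta,\eta)=\E[\ph_x|\zeta,\eta]$. Given $\zeta$ and $\eta$, the field on $\Lambda_+$ has a $\ph^4$ law with mass $r$. Thus $Z$ does not depend on $\W$, and $0\le\nabla_\eta Z\le f$ by \eqref{e:DSS}. Moreover,
\[
m_x(\eta)-m_{\mathsf Rx}(\eta)=\E^\W\big[Z(\zeta,\eta)-Z(\zeta,\eta\circ\mathsf R)\,\big|\,\eta\big]\;.
\]
The pair $(\zeta,\eta\circ\mathsf R)$ has the law that $(\zeta,\eta)$ has under the reflected weight, which is also admissible. By Lemma~\ref{l:Dir}, it is therefore enough to find a function $\bar Z(\zeta)$, not depending on $\W$, such that
\begin{equation}\label{e:Zbar}
\|Z(\zeta,\eta)-\bar Z(\zeta)\|_{L^q(\P^\W)}\lesssim\sqrt q\,(\|f\|_1+\|f\|_2)\;.
\end{equation}
We take $\bar Z(\zeta)=\E_H[Z|\zeta]$.

Sample $\zeta$ from $\P^\W$. Given $\zeta$, couple $\eta^-\le\eta\le\eta^+$, where $\eta^\pm$ has law $\P_{\pm H}(\cdot\,|\zeta)$. Then
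\[
|Z(\zeta,\eta)-Z(\zeta,\eta^+)|\le\scal{f,\eta^+-\eta^-}\;,\qquad\|Z(\zeta,\eta^+)-\bar Z(\zeta)\|_{L^q}\le2\|\scal{f,\eta^+}\|_{L^q}\;,
\]
where the second bound is Lemma~\ref{l:mom}(b) applied conditionally on $\zeta$. The law of $\zeta$ lies between its laws under $\P_{\pm H}$, and the conditional laws $\P_h(\cdot\,|\zeta)$ increase with $\zeta$ and $h$. Hence Lemma~\ref{l:mom}(a) applies to both $\eta^+$ and $\eta^-$, and \eqref{e:Zbar} follows.
\end{proof}

\section{Moving barriers}\label{s:barriers}

In this section we bound the effect of a small translation on an increasing observable, and deduce the comparison principle. We set $\delta=2\eps$ and $\tau f=f(\cdot-\delta e)$, and write $\tau\nu$ for the image of a measure $\nu$ under $\tau$.

\subsection{The cost of a translation}

\begin{proposition}\label{p:transl}
There is $C$ such that, with $K=C\sqrt{\log N}$, for every admissible $\W$ and every smooth increasing $u\colon\R^\Lambda\to[0,1]$, the measure $\nu=\nu^\W$ satisfies
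\begin{equation}\label{e:transl}
|\tau\nu(u)-\nu(u)|\le K\delta\,\big(\nu(\|\nabla u\|_1)+N^{-20}\big)\;.
\end{equation}
\end{proposition}

\begin{proof}
Let $\varrho$ be the density of $\eta$ under $\P^\W$ with respect to the law of $\sqrt\sigma\,w$. Then
\[
V(\eta):=\sigma\nabla\log\varrho(\eta)=\sigma m(\eta)+h^\W(\eta)\;.
\]
By Lemma~\ref{l:m} and admissibility,
\begin{equation}\label{e:V}
\E\|V\|_2\lesssim N^{3/2}\;,\qquad\big(\E\|D_\ell V\|_q^q\big)^{1/q}\lesssim\sqrt q\,N^{3/q}\ell^\kappa\;.
\end{equation}
For a contraction $A$ of $L^2(\Lambda)$, set $\eta^A=A\eta+\sqrt\sigma(1-AA^*)^{1/2}w'$, where $w'$ is a new white noise. If $\varrho$ is replaced by $1$, then $(\eta,\eta^A)$ is Gaussian, and only its cross-covariance depends on $A$. The Gaussian interpolation formula, applied to $\varrho(\eta)U(\eta^A)$, therefore gives
\begin{equation}\label{e:interp}
\frac d{d\theta}\,\E\,U(\eta^{A_\theta})=\E\scal{\nabla U(\eta^{A_\theta}),\dot A_\theta V(\eta)}
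\end{equation}
for every smooth path of contractions and every smooth bounded $U$ with bounded gradient. We will use the path $B_\theta=1+\theta(\tau-1)$, $\theta\in[0,1]$.

\smallskip\noindent\textit{Step 1: the law of $\eta^{B_\theta}$ is close to that of $\eta$.}
If $|U|\le1$, integration by parts in $w'$ bounds the right hand side of \eqref{e:interp} by $(1-\|A_\theta\|^2)^{-1/2}\,\E\|\dot A_\theta V\|_2$. Let $\alpha=1-\delta^\kappa$. We join $1$ to $B_\theta$ by the three segments
\[
1\to\alpha\to\alpha B_\theta\to B_\theta\;.
\]
By \eqref{e:V}, the first and the last contribute $O(\sqrt{1-\alpha}\,N^{3/2})$, and the middle one contributes $O((1-\alpha)^{-1/2}\delta^\kappa N^{3/2})$. The total variation distance between the two laws is thus $O(\delta^{\kappa/2}N^{3/2})$.

The function $\mathfrak d$ of Lemma~\ref{l:c} is bounded by $N^{3/2}$ and satisfies $\E\mathfrak d(\eta)\le\nu(\|\nabla u\|_1)$. For $\eps$ small we obtain
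\begin{equation}\label{e:dtheta}
\E\,\mathfrak d(\eta^{B_\theta})\le z:=\nu(\|\nabla u\|_1)+N^{-20}\;.
\end{equation}

\noindent\textit{Step 2: sharing the derivative.}
Take $U(\eta)=\mu^r_\eta(u)$, so that $\nabla U=c_\eta$, $\E U(\eta)=\nu(u)$ and $\E U(\tau\eta)=\tau\nu(u)$. By \eqref{e:interp},
\[
\tau\nu(u)-\nu(u)=\int_0^1\E\scal{c,D_\delta V}\,d\theta\;,
\]
where $c$ is evaluated at $\eta^{B_\theta}$ and $V$ at $\eta$. Iterating $D_{2\ell}=2D_\ell+D_\ell^2$ gives
\[
\delta^{-1}\scal{c,D_\delta V}=\scal{c,D_1V}-\sum_\ell\frac1{2\ell}\scal{D_\ell^*c,D_\ell V}\;,
\]
with the sum running over dyadic $\ell\in[\delta,1)$. Let $q=\log N$. We apply H\"older's inequality on the product of $\Lambda$ and the probability space, interpolating the factor $D_\ell^*c$ between $L^1$ and $L^2$. Lemma~\ref{l:c}, \eqref{e:V} and \eqref{e:dtheta} yield
\begin{align*}
\E|\scal{D^*_\ell c,D_\ell V}|&\le\big(\E\|D_\ell^*c\|_1\big)^{1-2/q}\big(\E\|D_\ell^*c\|_2^2\big)^{1/q}\big(\E\|D_\ell V\|_q^q\big)^{1/q}\\
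&\lesssim\sqrt q\,\ell^{1+\kappa-2/q}\log(2/\ell)\,z^{1-2/q}\;.
\end{align*}
In the same way $\E|\scal{c,D_1V}|\lesssim\sqrt q\,z^{1-2/q}$. Since $N$ is large we have $2/q\le\kappa/2$, so the sum over $\ell$ is bounded uniformly in $\eps$. Finally $z^{-2/q}\le e^{40}$, because $z\ge N^{-20}$.
\end{proof}

\subsection{The comparison principle}

We need a version of Theorem~\ref{t:barrier} in which the condition on the fields may fail with small probability.

\begin{proposition}\label{p:barrier}
Let $y_0=0,y_1,\dots,y_J$ be a path with steps of length $\delta$ along the axes, with $J\delta\le3N$. Let $\W$ be admissible, and let $\W_j$ and $\nu_j$ be the translates of $\W$ and $\nu^\W$ by $y_j$. Let $\|g\|_\infty\le H$, $T>0$ and $KJ\delta/T\le b\le H$, and set
\[
\mathfrak e=\max_j\E^{\W_j}\big\|(h^{\W_j}+b-g)_+\big\|_2^2\;.
\]
Then, for every increasing $F\colon\R^\Lambda\to[0,1]$ with bounded derivatives,
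\[
\nu_0(P_TF)\ge\nu_J(F)-N^{-10}-C(1+T)N^{3/2}\sqrt{\mathfrak e}\;.
\]
\end{proposition}

\begin{proof}
Let $\bar\nu_s$, $s\in[0,T]$, be the piecewise linear path of measures with $\bar\nu_{jT/J}=\nu_j$. (If $J=0$, take it constant.) Let $u$ be smooth and increasing with values in $[0,1]$. Applying \eqref{e:transl} from both ends of each step, we get
\begin{equation}\label{e:nudot}
|\partial_s\bar\nu_s(u)|\le b\,\bar\nu_s(\|\nabla u\|_1)+3KN^{-19}/T\;.
\end{equation}
On the other hand, integration by parts gives
\begin{equation}\label{e:ibp}
\nu_j(\mathcal Lu)=\E^{\W_j}\scal{g-h^{\W_j},\nabla u}\;.
\end{equation}
Since $\nabla u\ge0$, this implies
\[
\bar\nu_s(\mathcal Lu)\ge b\,\bar\nu_s(\|\nabla u\|_1)-\sqrt{\mathfrak e}\;\bar\nu_s(\|\nabla u\|_2^2)^{1/2}\;.
\]
Now take $u_s=P_{T-s}F$, which is increasing and satisfies $\partial_su_s=-\mathcal Lu_s$. In the derivative of $\bar\nu_s(u_s)$ the two terms containing $b$ cancel, and so
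\[
\nu_J(F)-\nu_0(P_TF)\le3KN^{-19}+\sqrt{\mathfrak e\,TI}\;,\qquad I=\int_0^T\bar\nu_s(\|\nabla u_s\|_2^2)\,ds\;.
\]
It remains to bound $I$. The function $u_s^2$ is also increasing, and $\partial_su_s^2=2\|\nabla u_s\|_2^2-\mathcal L(u_s^2)$. Hence \eqref{e:nudot} and \eqref{e:ibp} give
\[
2I\le2+C\int_0^T\bar\nu_s(\|\nabla u_s\|_1)\,ds\le2+CN^{3/2}\sqrt{TI}\;,
\]
so that $I\lesssim1+TN^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:barrier}]
Apply Proposition~\ref{p:barrier}, with $2H$ in place of $H$, to $\W=\scal{h,\eta}/\sigma$, $y_j=j\delta e$, $J=\lfloor vT/\delta\rfloor$ and $b=Kv$. The assumption gives $b\le2H$ and $\mathfrak e=0$. It remains to let $\eps\to0$.
\end{proof}

\section{Equilibrium estimates}\label{s:statics}

In this section we show that changing the field in a cube has a cost of surface order, and we derive large deviation bounds for the phases of blocks.

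\subsection{Decoupling}

\begin{lemma}\label{l:dec}
Let $D$ be a cube of side at most $3L$, or the complement of such a cube. Let $h,h'$ be bounded by $H$ and agree outside $D$, with $h'-h$ of constant sign. Let $\varrho$ be the density of the law of $\eta|_{D^c}$ under $\P_{h'}$ with respect to its law under $\P_h$. Then $\E_h\varrho^p\le e^{C_pL^2}$ for every $p\in\R$.
\end{lemma}

\begin{proof}
Assume that $h'\ge h$; the other case is the same with $-\log\varrho$ in place of $\log\varrho$. Given $\eta|_{D^c}$, the field $\ph$ has a $\ph^4$ law with mass $a$ in $D$ and $r$ outside. For $x\in D^c$,
\[
\nabla_x\log\varrho=\E_{h'}[\ph_x\,|\,\eta|_{D^c}]-\E_h[\ph_x\,|\,\eta|_{D^c}]\;.
\]
By \eqref{e:DSS} this lies in $[0,2y(x)]$, where $y$ is the magnetisation for the same masses in the field $\bar h=(h'-h)/2\le H\1_D$. Griffiths' inequality gives $y\le\mu_H(\ph_0)\lesssim1$.

Apply Lemma~\ref{l:res} with $s=\sigma\1_D$ and $u=\scal{\bar h,\ph}$ in the field $\theta\bar h$, and integrate over $\theta\in[0,1]$. This gives $y\le G_r*(\bar h+\sigma\1_Dy)$. Therefore
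\[
0\le\nabla\log\varrho\le f:=C\,\1_{D^c}\,(G_r*\1_D)\;.
\]
The function $f$ is bounded, and $\|f\|_1\lesssim L^2\int|x|G_r\lesssim L^2$ by Lemma~\ref{l:grad}. Lemma~\ref{l:mom} now shows that $\E_h\exp(p(\log\varrho-\E_h\log\varrho))\le e^{C_pL^2}$. Since $\E_h\varrho=1$, it also follows that $-CL^2\le\E_h\log\varrho\le0$.
\end{proof}

\subsection{Phases of blocks}

From now on the parameters are given by \eqref{e:param}. We write $\ph_A$ for the average of $\ph$ over a set $A$, and $\square$ denotes a cube of the unit grid. We use two known facts about the continuum measure $\mu$.

First, there is an absolute constant $C_0$ such that, for $\beta$ large and any set $\mathcal S$ of unit cubes,
\begin{equation}\label{e:CGW}
\mu\Big(\exp\sum_{\square\in\mathcal S}\frac{|\Phi_\square^2-\beta|}\m\Big)\le e^{C_0|\mathcal S|}\;.
\end{equation}
This follows from the moment bound of \cite[Sec.~3]{CGW22} on which their Peierls estimate is based. That bound states that the expectation of $\prod_{\square\in\mathcal S}\cosh Q_1(\square)\cosh Q_2(\square)$ is at most $e^{C|\mathcal S|}$, for variables satisfying $Q_1(\square)+Q_2(\square)=(\beta-\Phi_\square^2)/\m$. In particular $\log\mu(e^{2H\Phi(1)})\lesssim N^3$, which implies \eqref{e:M} by convexity.

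Second, Gaussian domination \cite{FSS76} states that
\begin{equation}\label{e:GD}
\mu(e^{\Phi(f)})\le e^{\frac12\scal{f,(-\Delta)^{-1}f}}\qquad\text{if }\textstyle\int f=0\;.
\end{equation}

For a block $B$, let $\eta_B$ be the average of $\eta/\sigma$ over $B$. We call $B$ \emph{plus} if $\eta_B\ge\frac34\m$ and \emph{minus} if $\eta_B\le-\frac34\m$. Let $B^*$ be the cube formed by $B$ and its $26$ neighbours. We call $B$ \emph{bad} unless the blocks of $B^*$ are all plus or all minus, and we write $\mathcal N$ for the number of bad blocks.

\begin{lemma}\label{l:bad}
If $\beta$ is large enough, then $\E_0e^{n\mathcal N/2}\le3$.
\end{lemma}

\begin{proof}
The law of the averages $\eta_B$ converges in total variation as $\eps\to0$, so it suffices to prove the bound with constant $2$ in the continuum. Set
\[
Z_B=\sum_{\square\subset B^*}(\Phi_\square-\Phi_{B^*})^2+\sum_{\square\subset B^*}\frac{|\Phi_\square^2-\beta|}\m+n^3\sum_{B'\subset B^*}w_{B'}^2\;.
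\]
Suppose that $Z_B\le\m n^3/8$. Then $|\Phi_{B'}-\Phi_{B^*}|$ and $|w_{B'}|$ are at most $\sqrt\m$ for all $B'\subset B^*$. Since $\big||\Phi_\square|-\m\big|\le|\Phi_\square^2-\beta|/\m$, we also have $\big||\Phi_{B^*}|-\m\big|\le\sqrt\m+\m/8$. For $\beta$ large, $B$ is then not bad.

Consider $j$ blocks for which the cubes $B^*$ are disjoint. We claim that, for absolute constants $c_1,C_1>0$,
\begin{equation}\label{e:ZB}
\E_0\exp\Big(c_1n^{-2}\sum_BZ_B\Big)\le e^{C_1nj}\;.
\end{equation}
By H\"older's inequality the three parts of $Z_B$ can be treated separately. The second is handled by \eqref{e:CGW} and Jensen's inequality, and the third is a $\chi^2$ variable.

The first part sums to $\|\Pi\Phi\|_2^2$, where $\Pi$ is the orthogonal projection onto functions which are constant on unit cubes, have mean zero on each $B^*$, and vanish elsewhere. Averaging \eqref{e:GD} over Gaussian $f$ gives
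\[
\mu\big(e^{\theta\|\Pi\Phi\|_2^2/2}\big)\le\det(1-\theta A)^{-1/2}\;,\qquad A=\Pi(-\Delta)^{-1}\Pi\;.
\]
Comparison with the Neumann Laplacians of the cubes $B^*$ shows that $\|A\|\le Cn^2$ and $\operatorname{tr}A\le Cj\sum_{i\le27n^3}n^2i^{-2/3}\le Cjn^3$. This proves \eqref{e:ZB}.

For $\beta$ large, the $j$ blocks are therefore all bad with probability at most $e^{(C_1-c_1\m/8)nj}\le e^{-125nj}$. Any set $\mathcal B$ of blocks contains such a family with $j\ge|\mathcal B|/125$, so it consists of bad blocks with probability at most $e^{-n|\mathcal B|}$. Summing over $\mathcal B$ gives $\E_0e^{n\mathcal N/2}\le(1+e^{-n/2})^{N^3}\le2$.
\end{proof}

\subsection{A plus state}

Fix a smooth probability density $p_0$ supported in $(\frac12,\frac34)$, and set
\[
p(x)=N^{-3}p_0(x_1/N)\;,\qquad X=\scal{p,\eta}/\sigma\;.
\]
Let $\Theta$ be smooth and increasing, equal to $-N^2$ on $(-\infty,-\m/2]$ and to $0$ on $[\m/2,\infty)$, with $\Theta'\lesssim N^2$. We write $\P^+=\P^{\Theta(X)}$. The associated field $\Theta'(X)p$ is non-negative, is of size $O(1/N)$, is supported far from $Q$, and vanishes if $X\ge\m/2$.

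For a union of blocks $A$, let $f_A$ be $N^{-3}$ times the total volume of the blocks in $A$ which are not plus. We set $f=f_\T$.

\begin{lemma}\label{l:plus}
For $\beta$ large there is $c>0$ such that
\begin{equation}\label{e:plus}
\E^+\exp\big(cf^{2/3}N^2/n\big)\lesssim1\;,\qquad\P^+(X<\m/2)\lesssim e^{-cN^2/n}\;,
\end{equation}
and $d\P^+/d\P_0\le3$. Moreover, suppose that a law of $\eta|_A$ has a density of $L^2$ norm at most $e^{\mathfrak B}$ with respect to $\P^+$, or with respect to a law which dominates $\P^+$. Then, under that law,
\begin{equation}\label{e:fA}
\E f_A\lesssim\big(n(1+\mathfrak B)/N^2\big)^{3/2}\;.
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar p$ be obtained by averaging $p$ over each block. Let $\mathcal G$ be the event that the mean of $\eta_B^2$ over all blocks is at most $6\beta$ and that $|\scal{p-\bar p,\eta}|\le\sigma$. By \eqref{e:CGW}, a $\chi^2$ bound, and Lemma~\ref{l:mom}(a) with $|p-\bar p|\lesssim nN^{-4}$, we have $\P_0(\mathcal G^c)\lesssim e^{-cN^3}$.

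On $\mathcal G$, Cauchy--Schwarz gives $X\ge\frac34\m-C\sqrt f-1$. There is therefore $c_2>0$ such that $f\le c_2$ implies $X\ge\m/2$ on $\mathcal G$. Symmetrically, $X\le-\m/2$ on $\mathcal G$ if the proportion of blocks which are not minus is at most $c_2$.

A plus block with a neighbour which is not plus is bad, and so is a block which is neither plus nor minus. By the isoperimetric inequality on the torus, $\min(f,1-f)\lesssim(\mathcal Nn^2/N^2)^{3/2}$. If $\mathcal Nn^2/N^2$ is less than a small constant and the minimum is $1-f$, then all but a proportion $c_2$ of the blocks are minus. If $\mathcal Nn^2/N^2$ is larger than this constant, we simply use $f\le1$. Consequently
\[
f^{2/3}N^2/n\lesssim n\mathcal N\qquad\text{on }\mathcal G\cap\{X>-\m/2\}\;.
\]
By Lemma~\ref{l:bad}, we obtain
\[
\E_0\big[e^{cf^{2/3}N^2/n}\,;\,X>-\m/2\big]\lesssim1\;,\qquad\P_0(|X|<\m/2)\lesssim e^{-cN^2/n}\;.
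\]
In particular $\E_0e^{\Theta(X)}\ge\frac13$ by symmetry, which gives the bound on the density. Since $e^{\Theta(X)}=e^{-N^2}$ for $X\le-\m/2$, \eqref{e:plus} follows.

Finally, $f$ is decreasing in $\eta$, so the first bound in \eqref{e:plus} also holds for laws which dominate $\P^+$. Cauchy--Schwarz then gives $\E\exp(cf_A^{2/3}N^2/2n)\lesssim e^{\mathfrak B}$, which implies \eqref{e:fA}.
\end{proof}

\section{Proof of the Lifshitz law}\label{s:proof}

We now prove Theorem~\ref{t:main}. We work on the lattice, with continuous functions of block averages, so that the estimates pass to the limit $\eps\to0$. The results of the previous sections are applied with a fixed multiple of $H+1$ in place of $H$. Let $Q'=[-n,L+n)^3$.

\subsection{The droplet disappears}

Both upper bounds use the following consequence of Proposition~\ref{p:barrier}. Let $\W$ be admissible with $h^\W\le k$, so that $\nu^\W\preceq\mu_k$. Suppose that the path ends at $y\in(n\Z)^3$, that $T=t$, and that $h^\W\le1$ on the block $B-y$. Then
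\begin{equation}\label{e:upper}
\P\big(\Phi_{t,B}<\m/2\big)\le\limsup_{\eps\to0}\Big(2\,\P^\W(B-y\text{ is not plus})+N^{-10}+C(1+t)N^{3/2}\sqrt{\mathfrak e}\Big)\;.
\end{equation}
To see this, take for $F$ an increasing function of $\ph_B$ which vanishes below $\m/2$ and equals $1$ above $\frac35\m$. Since $P_tF$ is increasing, $\mu_k(P_tF)\ge\nu^\W(P_tF)$. Moreover, given $\ph$, the law of $\eta$ on $B-y$ is below that of $1+\sigma\ph+\sqrt\sigma\,w$. Hence, if $\ph_{B-y}<\frac35\m$, then $B-y$ fails to be plus with conditional probability at least $\frac12$.

\begin{proof}[Proof of Theorem~\ref{t:main}(ii)]
We may assume that $t\ge4KL^2$, as the claim is otherwise trivial. Let $d$ be the largest multiple of $n$ with $Kd^2\le t$, and set $b=1/d$. Then $d\ge L$, and $d\le N/2$ because $t\le N^2$.

Consider the tube $\Gamma=[0,L)^2\times[-d,L)$, and let $\Gamma'$ be obtained by adding one layer of blocks to it. Choose a Lipschitz field $h$, with values in $[-H-b,H/2]$, such that
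\[
h=-H-b\text{ on }Q\;,\quad h\le-b\text{ on }\Gamma\;,\quad h\ge-b\text{ outside }Q'\;,\quad h=H/2\text{ outside }\Gamma'\;.
\]
Then $h\le k$. For $s\in[0,d]$ the tube $\Gamma+se_3$ contains $Q$, so $h(\cdot-se_3)+b\le g$. Since also $Ks/t\le b$, the bound \eqref{e:upper} holds with $\P^\W=\P_h$ and $\mathfrak e=0$, for $B\subset Q$ and all $y=se_3$ with $s\in n\Z\cap[0,d]$.

Write $h=h_+-h_-$ and $A=\T\setminus Q'$. The density of $\eta|_A$ under $\P_h$ with respect to $\P_{h_+}$ is proportional to
\[
\varrho\,\exp\big(-\scal{h_-\1_A,\eta}/\sigma\big)\;,
\]
where $\varrho$ is the density of Lemma~\ref{l:dec} for $D=Q'$ and the fields $h_+$ and $h_+-h_-\1_{Q'}$. We have $h_-\1_A\le b\1_{\Gamma'}$ and $b|\Gamma'|\lesssim L^2$. By Lemmas~\ref{l:dec} and~\ref{l:mom}(a), the moments of orders $2$ and $-1$ of this product are at most $e^{CL^2}$. The normalised density therefore has $L^2$ norm at most $e^{CL^2}$.

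Since $h_+=H/2$ on the support of $p$, we have $\P_{h_+}\succeq\P^+$. By \eqref{e:fA}, the expected volume under $\P_h$ of all the blocks which are not plus is at most $|Q'|+C(nL^2)^{3/2}\lesssim n^{3/2}L^3$.

We now average \eqref{e:upper} over $B\subset Q$ and over the at least $d/n$ values of $s$. Each block occurs at most $L/n$ times as $B-se_3$. The left hand side of (ii) is thus at most
\[
Cn^{3/2}L/d+N^{-10}\lesssim(\log N)^{7/4}L/\sqrt t\;.\qedhere
\]
\end{proof}

When $g=0$ there is no positive field available to hold the barrier in the plus phase. We use the weight $\Theta$ instead, whose field is almost never switched on.

\begin{proof}[Proof of Theorem~\ref{t:main}(iii)]
Set $b=3KN/t$ and $\mathfrak B=L^2+bN^3$. The claim is that the probability in (iii) is $O((n\mathfrak B/N^2)^{3/2})$. We may therefore assume that $n\mathfrak B/N^2$ is less than a small constant.

Let $\psi$ be a Lipschitz function with $\1_Q\le\psi\le\1_{Q'}$, and set
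\[
h=-b-H\psi\;,\qquad\W=\scal{h,\eta}/\sigma+\Theta(X)\;.
\]
This weight is admissible, and $h^\W=h+\Theta'(X)p\le\min(k,1)$.

Let $A=\T\setminus Q'$, and note that $X$ is a function of $\eta|_A$. The density of $\eta|_A$ under $\P^\W$ with respect to $\P^+$ is proportional to $\varrho\exp(-b\scal{\1_A,\eta}/\sigma)$, where $\varrho$ is the density of Lemma~\ref{l:dec} for $D=Q'$ and the fields $0$ and $h\1_{Q'}$. Since $d\P^+/d\P_0\le3$, we see as above that the normalised density has $L^2$ norm at most $e^{C\mathfrak B}$. Lemma~\ref{l:plus} gives
\[
\E^\W f\lesssim(n\mathfrak B/N^2)^{3/2}\;,\qquad\P^\W(X<\m/2)\lesssim e^{C\mathfrak B-cN^2/2n}\le e^{-cN^2/4n}\;.
\]
(The blocks of $Q'$ contribute at most $(3L/N)^3$ to $f$, which is of lower order.)

Since $h+b\le0\le g$, along any path we have
\[
\mathfrak e\le\E^\W\|\Theta'(X)p\|_2^2\lesssim Ne^{-cN^2/4n}\;.
\]
For $t\le e^N$, the last term in \eqref{e:upper} is then less than $N^{-10}$. Every point $y$ of the block lattice can be reached by a path of length at most $3N$, so \eqref{e:upper} holds for all such $y$. Averaging over $y$ gives $\P(\Phi_{t,B}<\m/2)\lesssim(n\mathfrak B/N^2)^{3/2}+N^{-10}$, and the second term is absorbed by the first.
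\end{proof}

\subsection{The droplet survives}

For the lower bound we compare the motion of the interface with the entropy which it can dissipate. The test function is in the spirit of \cite{BM02}.

\begin{proof}[Proof of Theorem~\ref{t:main}(i)]
We may assume that $n\sqrt t\le L$. Set $\gamma=(nL\sqrt t)^{-1/2}$, so that $1/L\le\gamma\le1/n$. By monotonicity we may replace $g$ by $H\1_{Q^c}$ and the initial law by $\mu_{k_+}$, where
\[
k_\pm=\pm H\1_{Q^c}-\gamma\1_Q\;.
\]
Let $\nu_s$ be the law at time $s$. Choose smooth increasing functions $\vartheta$ and $\vartheta_0$ with derivative at most $1$, which rise from $0$ to $1$ on $[-\frac35\m,-\frac12\m]$ and on $[-\frac34\m,-\frac7{10}\m]$ respectively. Set
\[
\Xi(\ph)=n^3\sum_{B\subset Q}\vartheta(\ph_B)\;,\qquad\Xi_0(\eta)=n^3\sum_{B\subset Q}\vartheta_0(\eta_B)\;.
\]
The left hand side of (i) is bounded by the limit of $L^{-3}\nu_t(\Xi)$.

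\smallskip\noindent\textit{Step 1: the initial value.}
Conditioning on $\ph$ shows that $\nu_0(\Xi)\le2\,\E_{k_+}\Xi_0$. By Lemma~\ref{l:dec} with $D=Q^c$, the law of $\eta|_Q$ under $\P_{k_+}$ has relative entropy $O(L^2)$ with respect to its law under $\P_{k_-}$. The entropy inequality gives
\[
\gamma\,\E_{k_+}\Xi_0\le CL^2+\log\E_{k_-}e^{\gamma\Xi_0}\le CL^2+\gamma\,\E^\W\Xi_0\;,
\]
where $\W=\scal{k_-,\eta}/\sigma+\gamma\Xi_0$ and the second bound is by convexity.

Since $h^\W\le-H\1_{Q^c}$, the law $\P^\W$ is below $\P_{-H\1_{Q^c}}$, which in turn is below the image of $\P^+$ under a change of sign. By \eqref{e:fA} with $\mathfrak B=0$, we get $\E^\W\Xi_0\lesssim N^3(n/N^2)^{3/2}=n^{3/2}$. Hence
\begin{equation}\label{e:init}
\nu_0(\Xi)\lesssim L^2/\gamma\;.
\end{equation}

\noindent\textit{Step 2: the size of the interface.}
The relative entropy is non-increasing in time. Bounding it initially by the symmetrised relative entropy, we get
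\begin{equation}\label{e:ent}
\Ent(\nu_s|\mu_g)\le\Ent(\nu_0|\mu_g)\le\gamma\,(\mu_g-\nu_0)\big(\scal{\1_Q,\ph}\big)\lesssim\gamma L^3\;.
\end{equation}
Let $\mathcal N_Q\le\mathcal N$ be the number of blocks of $Q$ which are neither plus nor minus. It is a function of $\eta|_Q$. Lemma~\ref{l:dec} with $D=Q^c$, Lemma~\ref{l:bad} and Cauchy--Schwarz give $\E_ge^{n\mathcal N_Q/4}\le e^{CL^2}$.

Sample $\ph$ from $\nu_s$ and set $\eta=g+\sigma\ph+\sqrt\sigma\,w$. The relative entropy of this pair with respect to $\P_g$ is $\Ent(\nu_s|\mu_g)$. By the entropy inequality and \eqref{e:ent},
\[
n\,\E\mathcal N_Q\lesssim\gamma L^3+L^2\lesssim\gamma L^3\;.
\]
A block $B\subset Q$ with $\vartheta'(\ph_B)\ne0$ is counted in $\mathcal N_Q$ with conditional probability at least $\frac12$. Therefore
\begin{equation}\label{e:gradXi}
\nu_s(\|\nabla\Xi\|_2^2)=n^3\sum_{B\subset Q}\nu_s\big(\vartheta'(\ph_B)^2\big)\lesssim n^2\gamma L^3\;.
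\end{equation}

\noindent\textit{Step 3: dissipation.}
Write $\varrho_s=d\nu_s/d\mu_g$. Reversibility gives
\[
\partial_s\nu_s(\Xi)=-\nu_s\big(\scal{\nabla\Xi,\nabla\log\varrho_s}\big)\;,\qquad\partial_s\Ent(\nu_s|\mu_g)=-\nu_s\big(\|\nabla\log\varrho_s\|_2^2\big)\;.
\]
By Cauchy--Schwarz, \eqref{e:ent} and \eqref{e:gradXi}, we obtain $|\nu_t(\Xi)-\nu_0(\Xi)|\lesssim n\sqrt t\,\gamma L^3$. Together with \eqref{e:init} and the choice of $\gamma$, this yields
\[
L^{-3}\nu_t(\Xi)\lesssim\frac1{\gamma L}+n\sqrt t\,\gamma=2\Big(\frac{n\sqrt t}L\Big)^{1/2}\;,
\]
which is the required bound.
\end{proof}

\end{document}
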